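\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{restated}{Theorems \ref{main} and \ref{sets}}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Maj}{\mathfrak{M}}

\begin{document}

\title[The Erd\H{o}s discrepancy problem]{A superlogarithmic lower bound in the Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $f:\N\to\{-1,1\}$ let $\Delta(d)$ be the supremum over $n$ of $|f(d)+f(2d)+\dots+f(nd)|$. Tao proved that $\Delta$ is unbounded. We show that for every $f$ and every $\varepsilon>0$,
\[\Delta(d)>\exp\big((\log d)^{1/3-\varepsilon}\big)\]
for infinitely many $d$. In contrast, for each $Y$ there is a sequence with $\Delta(d)\ll\log Y$ for all $d\le Y$. We obtain the same lower bound for the discrepancy of any set of integers with respect to any density in $(0,1)$. The argument does not use correlations of multiplicative functions, and so also gives a different proof of Tao's theorem for signs.
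\end{abstract}

\maketitle

\section{Introduction}
Let $f:\N\to\{-1,1\}$, and measure its discrepancy along the multiples of $d$ by
\[\Delta(d)=\sup_{n\ge1}\Big|\sum_{j\le n}f(jd)\Big|,\]
the value $\infty$ being allowed. Erd\H{o}s~\cite{Erd} asked whether $\Delta$ must be unbounded. Tao~\cite{Tao1} proved that it must, by combining a reduction to multiplicative functions due to the Polymath5 project with his theorem on two-point correlations~\cite{Tao2}. Klurman~\cite{Klu} then showed that a multiplicative $f$ has $\Delta(1)<\infty$ only if it is periodic, in which case $\Delta$ is infinite at every period. Without multiplicativity, all the values $\Delta(d)$ can be finite. Our subject is how slowly they can grow.

\bigskip
\noindent\textbf{1.1.\ Earlier bounds}. If one takes all progressions of difference $d$, and not only the multiples of $d$, the growth is polynomial. Roth's theorem~\cite{Roth} gives discrepancy $\gg d^{1/2}$ for infinitely many $d$. Beck~\cite{Beck}, improving a bound of Cantor, Erd\H{o}s, Schreiber and Straus, constructed a sequence with discrepancy $\ll d^{8+\varepsilon}$ for all $d$. Roth's argument averages over the residue classes modulo $d$, and much less is known for the zero class alone. McNamara~\cite{McN} made Tao's proof quantitative, finding a sum of size $(\log\log x)^{1/484-o(1)}$ with $n\le x$ and $d\le e^x$.

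There is also a logarithmic obstruction, of the kind studied by Borwein, Choi and Coons~\cite{BCC}. Let $\chi$ be the nonprincipal character modulo $4$. Put $f(n)=\chi(n/2^k)$ if $2^k\|n$ with $k<K$, and $f(n)=(-1)^{n/2^K}$ if $2^K\mid n$. Summing over each of these $K+1$ classes separately gives
\[\Delta(d)\le K+1\qquad\text{for all }d\le2^K.\]
Thus no lower bound for $\max_{d\le Y}\Delta(d)$ that is uniform in $f$ can exceed $O(\log Y)$.

\bigskip
\noindent\textbf{1.2.\ Growth in terms of the difference}. We show that a fixed sequence cannot stay within any power of the logarithm.

\begin{theorem}\label{main}
Let $f:\N\to\{-1,1\}$ and $0<\gamma<1/3$. There are infinitely many $d$ such that
\[\sup_{n\ge1}\Big|\sum_{j\le n}f(jd)\Big|>\exp\big((\log d)^\gamma\big).\]
\end{theorem}

As in Roth's theorem, the density $1/2$ plays no special role.

\begin{theorem}\label{sets}
Let $\mathcal S\subset\N$, $0<\tau<1$ and $0<\gamma<1/3$. There are infinitely many $d$ such that
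\[\sup_{n\ge1}\big|\#\{j\le n:\ jd\in\mathcal S\}-\tau n\big|>\exp\big((\log d)^\gamma\big).\]
\end{theorem}

We do not expect the exponent $1/3$ to be optimal. By Beck's construction, Theorem~\ref{main} is false for $\gamma>1$. The sums that we find may be very long, so our results do not decide Erd\H{o}s's question whether there is always a sum of size $\gg\log x$ with $nd\le x$.

\bigskip
\noindent\textbf{1.3.\ Outline of the argument}. Klurman's proof computes the mean square of the sums of $f$ over short intervals. It uses the fact that, because $f$ takes the values $\pm1$, the terms in the resulting formula are either zero or bounded away from zero. We carry out this plan for an arbitrary sequence.

In Section~2 we find an interval on which $f$ is close to a periodic function $F$ with rapidly decaying Fourier coefficients. For this we use the Chinese Remainder Theorem to crowd many progressions with prime differences into a small set. The set, and this use of the Chinese Remainder Theorem, come from the work of Green and Ruzsa~\cite{GR} on the arithmetic Kakeya conjecture. The accompanying use of Hoeffding's inequality is modelled on~\cite{Tao2}.

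In Section~3 we show that the Fourier coefficients of $F$ are short combinations of roots of unity. This takes the place of an Euler product, and rests on an inequality of Loxton~\cite{Lox}. We deduce that a certain mean square $A$, taken over all dilates of $F$ by units, is large.

In Section~4 we construct a random integer $d\le\exp(O((\log A)^3))$ that imitates a random unit. In Section~5 we conclude that $\Delta(d)^2\gg A$ for some such $d$.

\section{Approximation by periodic functions}
We prove both theorems at once. From now on $f$ takes values in $\{\sigma_1,\sigma_2\}$, which is either $\{1,-1\}$ or $\{1-\tau,-\tau\}$. Thus $0<|\sigma_i|\le1$, and $\sigma_1-\sigma_2$ is a nonzero integer. We fix $0<\gamma<\beta<1/3$ and suppose, for a contradiction, that for some integer $d_0\ge3$,
\begin{equation}\label{hyp}
\Delta(d)\le\exp\big((\log d)^\gamma\big)\qquad\text{for all }d\ge d_0.
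\end{equation}
Implied constants may depend on $\sigma_1,\sigma_2,\gamma,\beta,d_0$. The letters $c,C$ denote positive absolute constants, not always the same.

Write $e(\theta)=e^{2\pi i\theta}$. For a periodic function $G$ on $\Z$, norms are taken with respect to the mean over a period. We write $G(n)=\sum_{\theta\in\mathbb Q/\Z}\widehat G(\theta)e(\theta n)$, and denote by $G_M$ the part of this sum in which $\theta$ has denominator exactly $M$. If $G$ has period $M$, then $dn$ is uniformly distributed on a subgroup of index $(d,M)$ in $\Z/M\Z$, so
\begin{equation}\label{dilate}
\|G(d\,\cdot)\|_2^2\le(d,M)\|G\|_2^2\le d\|G\|_2^2.
\end{equation}

The aim of this section is the following result.

\begin{prop}\label{model}
There are arbitrarily large $B$ for which there exists a periodic function $F:\Z\to\{\sigma_1,\sigma_2\}$ such that
\begin{equation}\label{energy}
\sum_{M}\min(M,B)\|F_M\|_2^2\le V:=\exp\big((\log B)^\beta\big)
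\end{equation}
and, for all $d_0\le d\le B$ and $1\le\ell\le B$,
\begin{equation}\label{window}
\Big\|\sum_{j\le\ell}F(d(\cdot+j))\Big\|_2\le2\Delta(d)+1.
\end{equation}
\end{prop}

We first record a standard consequence of Gallagher's theorem. The device for avoiding exceptional zeros is Maier's~\cite{Mai}.

\begin{lemma}\label{primes}
There are an integer $C_0\ge10$ and arbitrarily large integers $X$ with the following property. If $q\le X$, $(b,q)=1$, and $J\subset[X^{C_0},X^{C_0+1}]$ is an interval of length $X^{C_0-2}$, then
\[\sum_{\substack{p\in J\\ p\equiv b\ (\mathrm{mod}\ q)}}\log p\asymp\frac{|J|}{\varphi(q)}.\]
\end{lemma}
\begin{proof}
By the Landau--Page theorem, the $L$-functions of primitive characters of conductor at most $X^3$ have, in total, at most one real zero exceeding $1-c/\log X$. Call $X$ good if they have none exceeding $1-c/(2\log X)$. If a large integer is not good because of a zero $\beta_1$, increase it to the first $X$ with $\beta_1\le1-c/(2\log X)$. Then still $\beta_1>1-c/\log X$, so $X$ is good. Hence there are arbitrarily large good $X$.

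For good $X$ and $T=X^3$, Gallagher's theorem~\cite[Theorem 7]{Gal} gives
\[\sum_{q\le T}\ \sideset{}{^*}\sum_{\chi\ (\mathrm{mod}\ q)}\Big|\sum_{x<p\le x+h}\chi(p)\log p-1_{q=1}h\Big|\ll h\exp\Big(-c\frac{\log x}{\log T}\Big)\]
when $x/T\le h\le x$ and $\exp(\sqrt{\log x})\le T\le x^c$. If $C_0$ is large, the left side is at most $h/2$ for $J=(x,x+h]$. The lemma follows by orthogonality.
\end{proof}

Fix a large such $X$. Let $H$ be the largest power of $2$ not exceeding $\exp(\log X/(\log\log X)^2)$, and let $Q$ be the product of the first $\lceil75\log H\rceil$ odd primes. Then $H,Q=X^{o(1)}$ and $\log X=(\log H)^{1+o(1)}$. Put
\[U=X^{C_0},\qquad Y=QU,\qquad\Lambda=H^{10}U,\qquad Z=(\log X)^3.\]
For integers $Q\le\delta<2Q$, let $\mathcal P_\delta$ be the set of primes in $(\delta U,(\delta+1)U]$. Let $\Maj(T)$ be the set of $\theta\in\mathbb R/\Z$ within $1/U$ of a fraction with denominator at most $T$.

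\begin{lemma}\label{minor}
Let $1\le R\le H$ be an integer and $\theta\notin\Maj(RZ)$. For each $\delta$ and all complex numbers $x_j$,
\[\E_{p\in\mathcal P_\delta}\Big|\sum_{0\le j<R}x_je(jp\theta)\Big|^2\gg\frac1Z\sum_{0\le j<R}|x_j|^2.\]
\end{lemma}
\begin{proof}
We claim that every arc of length $1/(20R)$ contains $p\theta$ for a proportion $\gg1/(RZ)$ of the primes $p\in\mathcal P_\delta$.

Suppose first that $\theta=a/q+\vartheta$ with $(a,q)=1$, $q\le X$ and $|\vartheta|\le X/Y$. Cut $(\delta U,(\delta+1)U]$ into $X^2$ equal intervals. On each of them $p\vartheta$ varies by at most $1/X$. By Lemma~\ref{primes}, our proportion is at least a constant times the probability that $b/q+y\vartheta$ lies in the middle half of the arc. Here $b$ is a uniform reduced residue modulo $q$, and $y$ is an independent uniform real number in $(\delta U,(\delta+1)U]$.

If $|\vartheta|>1/U$, then $y\vartheta\bmod1$ has density at least $1/2$, and the claim follows. Otherwise $q>RZ$. By Iwaniec~\cite{Iwa}, the gaps between integers coprime to $q$ are $O((\log q)^2)=o(Z)$. Hence every interval of length $q/(40R)$ contains $\gg q/(RZ)$ such integers, and the claim follows again.

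Now suppose that $\theta$ has no such approximation, and let $1\le k\le H^2$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le Y/X$ and $|k\theta-a/q|\le X/(qY)$, and necessarily $kq>X$. Vinogradov's estimate~\cite[Chapter 13]{IK} and partial summation give
\[\sum_{p\in\mathcal P_\delta}e(kp\theta)\ll\big(Yq^{-1/2}+Y^{4/5}+(Yq)^{1/2}\big)(\log Y)^4\ll X^{-1/3}|\mathcal P_\delta|.\]
By the Erd\H{o}s--Tur\'an inequality the points $p\theta$ have discrepancy $O(H^{-2})$. This proves the claim.

Let $T(\xi)=\sum x_je(j\xi)$, and cut the circle into $20R$ equal arcs $J$. Then
\[\int_J|T|^2\le2|J|\min_J|T|^2+2|J|^2\int_J|T'|^2.\]
Summing over $J$ and using $\int|T'|^2\le(2\pi R)^2\int|T|^2$, we get $\sum_J\min_J|T|^2\gg R\sum|x_j|^2$. Together with the claim, this proves the lemma.
\end{proof}

For finitely supported $g$ write $\widetilde g(\theta)=\sum_ng(n)e(-n\theta)$. Put $K=\exp((\log2Y)^\gamma)$.

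\begin{lemma}\label{kakeya}
There is an integer $x_1\ge0$ such that $g(n)=f(x_1+n)1_{1\le n\le\Lambda}$ satisfies
\[\sum_{R\mid H}R\int_{\theta\notin\Maj(RZ)}|\widetilde g(\theta)|^2d\theta\ll ZK^2\Lambda\log H.\]
\end{lemma}
\begin{proof}
Let $r_\delta\in[0,Q)$ be the residue of $\delta^2$ modulo $Q$, and put
\[\mathcal G=\{r_\delta+j\delta:\ Q\le\delta<2Q,\ 0\le j<H\}\subset[0,2HQ).\]
For fixed $j$, the polynomial $\delta^2+j\delta$ takes at most two thirds of the values modulo any odd prime. It therefore takes at most $H^{-30}Q$ values modulo $Q$, and $|\mathcal G|\le2H^{-28}Q$. So the set $\mathcal W$ of integers in $\bigcup_{a\in\mathcal G}(aU,aU+2\Lambda]$ has $|\mathcal W|\le4H^{-18}Y$. For $p\in\mathcal P_\delta$, $1\le n\le\Lambda$ and $0\le j<H$ we have
\begin{equation}\label{line}
r_\delta U+n+jp=(r_\delta+j\delta)U+n+j(p-\delta U)\in\mathcal W.
\end{equation}

For numbers $z_0,\dots,z_{H-1}$ of modulus at most $1$, define
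\[\Phi\big((z_j)\big)=\sum_{R\mid H}\frac RH\sum_{0\le i<H/R}\Big|\sum_{iR\le j<(i+1)R}z_j\Big|^2\le2H^2.\]
For $h:\mathcal W\to\{\sigma_1,\sigma_2\}$ and $p\in\mathcal P_\delta$, let $\Phi_h(p,n)$ be its value at $z_j=h(r_\delta U+n+jp)$. Choose $n_p\in[1,\Lambda]$ independently and uniformly for all primes $Y<p\le2Y$. For each $h$, Hoeffding's inequality shows that
\begin{equation}\label{hoeff}
\E_p\E_{n\le\Lambda}\Phi_h(p,n)\le\E_p\Phi_h(p,n_p)+1
\end{equation}
fails with probability at most $\exp(-cY/(H^4\log Y))$. There are only $2^{|\mathcal W|}$ functions $h$. We may therefore fix the $n_p$ so that \eqref{hoeff} holds for all $h$.

By the Chinese Remainder Theorem there is $x_0\ge0$ with $p\mid x_0+r_\delta U+n_p$ for all $\delta$ and all $p\in\mathcal P_\delta$. Take $h(w)=f(x_0+w)$. Each inner sum in $\Phi_h(p,n_p)$ is now a sum of $f$ over consecutive multiples of $p$, so it has modulus at most $2K$ by \eqref{hyp}. By \eqref{hoeff}, there is a $\delta$ with
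\[\E_{p\in\mathcal P_\delta}\E_{n\le\Lambda}\Phi_h(p,n)\ll K^2\log H.\]

Put $g_j(n)=h((r_\delta+j\delta)U+n)1_{1\le n\le\Lambda}$. By \eqref{line},
\[\E_{p\in\mathcal P_\delta}\sum_{n\in\Z}\Phi\Big(\big(g_j(n+j(p-\delta U))\big)_j\Big)\ll K^2\Lambda\log H,\]
since the terms with $n\notin[1,\Lambda-HU]$ contribute at most $4H^3U$. We apply Parseval's identity in $n$ to each inner sum, and then Lemma~\ref{minor} with the coefficients $\widetilde g_j(\theta)e(-j\delta U\theta)$. This gives
\[\frac1H\sum_{0\le j<H}\sum_{R\mid H}R\int_{\theta\notin\Maj(RZ)}|\widetilde g_j(\theta)|^2d\theta\ll ZK^2\Lambda\log H.\]
One of the $g_j$ is the required function.
\end{proof}

To pass from an interval to a full period we need a hypercontractive inequality. Its proof is the usual tensorization argument.

\begin{lemma}\label{hyper}
Every real periodic $G$ satisfies $\|G\|_6^2\ll\sum_MM\|G_M\|_2^2$.
\end{lemma}
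\begin{proof}
Suppose first that the period is a power of $p$. Expand $(G_1+(G-G_1))^6$. The linear term in $G-G_1$ has mean zero, so $\|G\|_6^2\le G_1^2+C\|G-G_1\|_6^2$. Also $\|G_{p^j}\|_6\le p^{j/3}\|G_{p^j}\|_2$, because $G_{p^j}$ has period $p^j$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{tensor}
\|G\|_6^2\le\sum_Mw(M)\|G_M\|_2^2,\qquad w(M)=C^{\omega(M)}M^{5/6}.
\end{equation}
If \eqref{tensor} holds for two coprime periods, it holds for their product. Indeed, write $G=G(x,y)$, and let $G^{(M)}$ be the part with denominator $M$ in $x$. By Minkowski's inequality,
\[\|G\|_6^2\le\Big\|\sum_Mw(M)\E_x|G^{(M)}(x,y)|^2\Big\|_{L^3(y)}\le\sum_Mw(M)\E_x\|G^{(M)}(x,\cdot)\|_6^2,\]
and we apply \eqref{tensor} in $y$. So \eqref{tensor} holds for all periods, and $w(M)\ll M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
Take $g$ from Lemma~\ref{kakeya} and put
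\[V_1=Z^2K^2\log H=\exp\big((\log H)^{\gamma+o(1)}\big).\]
The arcs of $\Maj(H)$ are disjoint. Let $q(\theta)$ be the denominator of the centre of the arc containing $\theta$, and let $q(\theta)=H$ outside $\Maj(H)$. If $q(\theta)>2Z$ and $R$ is the largest power of $2$ with $RZ<q(\theta)$, then $\theta\notin\Maj(RZ)$ and $q(\theta)\le2RZ$. Hence
\[\int_0^1q(\theta)|\widetilde g(\theta)|^2d\theta\ll V_1\Lambda.\]
For each centre $r$ put $c_r(t)=\int_{|\vartheta|\le1/U}\widetilde g(r+\vartheta)e(\vartheta t)\,d\vartheta$. Parseval's identity gives $\sum_{t\in\Z}\sum_rq(r)|c_r(t)|^2\ll V_1\Lambda$. For $1\le h\le H^{100}$ it also gives
\[\sum_{t\in\Z}\Big|g(t+h)-\sum_rc_r(t)e(r(t+h))\Big|^2\ll\int_{\theta\notin\Maj(H)}|\widetilde g|^2+\frac{h^2\Lambda}{U^2}\ll\frac{V_1\Lambda}H.\]
Average over $h$, choose a suitable $t\in[0,\Lambda/2]$ by Markov's inequality, and translate by $x_1$. We obtain an interval $I$ of $H^{100}$ positive integers and a periodic function $P=\sum_{M\le H}P_M$ with
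\begin{equation}\label{approx}
\E_{n\in I}|f(n)-P(n)|^2\ll\frac{V_1}H,\qquad\sum_MM\|P_M\|_2^2\ll V_1.
\end{equation}
The function $P$ is real, since $c_{-r}=\overline{c_r}$.

We have $\sum_\theta|\widehat P(\theta)|\le H\|P\|_2\le H^2$. For $k\le6$ the frequencies of $P^k$ have denominators at most $H^6$, so the means of $P^k$ over $I$ and over a period differ by $O(H^{-82})$. In particular $\E_IP^6\ll V_1^3$, by Lemma~\ref{hyper}.

Let $F(n)$ be an element of $\{\sigma_1,\sigma_2\}$ nearest to $P(n)$, with ties going to $\sigma_1$. Put $\Psi=(P-\sigma_1)(P-\sigma_2)$. Then $|F-P|\le2|\Psi|$ everywhere, and $\Psi^2\le|P-f|(1+|P|)^3$ on $I$. By the Cauchy--Schwarz inequality,
\[\|F-P\|_2^2\ll\E_I\Psi^2+H^{-82}\ll V_1^2H^{-1/2}\ll H^{-1/3}.\]
With $B=H^{1/100}$, this and \eqref{approx} give \eqref{energy}.

Finally, let $d_0\le d\le B$ and $\ell\le B$. The integers $x$ with $d(x+1),\dots,d(x+\ell)\in I$ form an interval of length at least $H^{100}/(2d)$. On it $|\sum_{j\le\ell}f(d(x+j))|\le2\Delta(d)$. Replacing $f$ by $P$ changes the root mean square of this sum by $O(\ell(dV_1/H)^{1/2})=o(1)$. Passing to a full period changes the mean square by $O(\ell^2dH^{-94})=o(1)$. Replacing $P$ by $F$ changes the root mean square by $O(\ell d^{1/2}H^{-1/6})=o(1)$, by \eqref{dilate}. This proves \eqref{window}.
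\end{proof}

\section{Fourier coefficients of two-valued functions}
Let $\zeta_M=e(1/M)$. For $\alpha\in\mathbb Q(\zeta_M)$, let $\M(\alpha)$ be the mean of $|\alpha'|^2$ over the conjugates $\alpha'$ of $\alpha$. A nonzero algebraic integer has $\M(\alpha)\ge1$, by the inequality of the arithmetic and geometric means. We need a weak form of Loxton's theorem~\cite{Lox}. For completeness we include a short proof, based on two identities of Cassels~\cite{Cas}.

\begin{lemma}\label{loxton}{\bf[Loxton]}
Every $\alpha\in\Z[\zeta_M]$ can be written as $\sum_{r\bmod M}w_r\zeta_M^r$ with $w_r\in\Z$ and
\[\sum_r|w_r|\le\M(\alpha)^2\prod_{p\mid M}\Big(1+\frac Cp\Big).\]
\end{lemma}
\begin{proof}
We use induction on $M$, the case $M=1$ being clear. If $p^2\mid M$, write $\alpha=\sum_{0\le i<p}\zeta_M^i\alpha_i$ with $\alpha_i\in\Z[\zeta_{M/p}]$. Taking the trace to $\mathbb Q(\zeta_{M/p})$ shows that $\M(\alpha)=\sum\M(\alpha_i)$, and the result follows.

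If $p\|M$, write $\alpha=\sum_{0\le i<p}\zeta_p^i\alpha_i$ with $\alpha_i\in\Z[\zeta_{M/p}]$. Put $x_i=\M(\alpha_i-\frac1p\sum_j\alpha_j)^{1/2}$ and $s=\sum x_i^2$. Taking the trace now shows that $\M(\alpha)=ps/(p-1)\ge s$. For every $j$ we have $\alpha=\sum_i\zeta_p^i(\alpha_i-\alpha_j)$ and $\M(\alpha_i-\alpha_j)\le(x_i+x_j)^2$. So it suffices to find $j$ with
\[\sum_i(x_i+x_j)^4\le(1+C/p)s^2.\]
Write $\max x_i^2=s-b^2$ with $b\ge0$, and let $x_j$ be the least of the $x_i$. Then $x_j\le b/\sqrt{p-1}$, and
\begin{align*}
\sum_i(x_i+x_j)^4&=\sum_ix_i^4+4x_j\sum_ix_i^3+O\Big(\frac{s^2}p\Big)\\
&\le(s-b^2)s+\frac{4bs^{3/2}}{\sqrt{p-1}}+O\Big(\frac{s^2}p\Big).
\end{align*}
The middle term is at most $b^2s+4s^2/(p-1)$, which completes the proof.
\end{proof}

For the rest of the paper $B,V,F$ are as in Proposition~\ref{model}, with $B$ large. For $M\ge2$ and $(v,M)=1$ put
\[\psi_M(v)=M\widehat F(v/M),\qquad a_M=M\|F_M\|_2^2=\frac1M\sideset{}{^*}\sum_{v\bmod M}|\psi_M(v)|^2,\]
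where the star restricts the sum to reduced residues. Let $b_M$ be the least value of $\sum_r|w_r|$ over all complex $w_r$ such that
\begin{equation}\label{rep}
\psi_M(v)=\sum_{r\bmod M}w_re(vr/M)\qquad\text{whenever }(v,M)=1.
\end{equation}
We set
\[A(R)=\sum_{2\le M\le R}a_M,\qquad S(R)=\sum_{2\le M\le R}\sqrt{a_M}.\]
By \eqref{energy}, for $R\le B$ we have
\begin{equation}\label{tail}
A(R)\le V,\qquad\sum_{M>R}\|F_M\|_2^2\le V/R.
\end{equation}
The next proposition turns these $\ell^2$ bounds into $\ell^1$ bounds. It is the only place where we use that $\sigma_1-\sigma_2$ is an integer.

\begin{prop}\label{sparse}
If $V\le R\le B^{1/3}$, then
\begin{equation}\label{l1}
S(R)\le(\log\log R)^C\big(1+A(R^3)\big).
\end{equation}
If $V\le R\le B^{1/12}$, then
\begin{equation}\label{wiener}
\sum_{2\le M\le R}b_M\le(\log\log R)^C\big(1+A(R^{12})\big)^3.
\end{equation}
\end{prop}
\begin{proof}
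Let $\lambda=C\log\log R$, so that $M/\varphi(M)\le\lambda$ and $\sum_{k\mid M}k\le\lambda M$ for $M\le R^3$. Fix $2\le M\le R$ and a period $N$ of $F$ divisible by $M$. Describe $n\bmod N$ by the base $p$ digits of $n\bmod p^k$, for all $p^k\|N$. Then $n$ corresponds to a pair $(r,y)$, where $r=n\bmod M$ records the lowest $v_p(M)$ digits for each $p$, and $y$ records the other digits. Put
\[\alpha_y(v)=\sum_{r\bmod M}F(r,y)e(-vr/M),\qquad(v,M)=1.\]
This sum is unchanged if $F$ is replaced by the integer-valued function $F-\sigma_1$. So the $\alpha_y(v)$ are the conjugates of $\alpha_y(1)\in\Z[\zeta_M]$. Moreover
\begin{equation}\label{average}
\psi_M(v)=\E_y\alpha_y(v).
\end{equation}

For any function $G$ of period $N$, Parseval's identity gives
\[\M_y(G):=\frac1{\varphi(M)}\sideset{}{^*}\sum_v\Big|\sum_rG(r,y)e(-vr/M)\Big|^2\le\lambda M\,\E_r|G(r,y)|^2.\]
Here $\M_y^{1/2}$ is a seminorm and $\M_y(F)=\M(\alpha_y(1))$. If $M\nmid M'$, then for some $p\mid M$ the function $F_{M'}(r,y)$ does not depend on the highest base $p$ digit of $r$. It then has period $M/p$ in $r$, so $\M_y(F_{M'})=0$. Consequently
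\[\E_y\M_y(F)\le E_M:=\lambda M\sum_{M':\,M\mid M'}\|F_{M'}\|_2^2.\]
Splitting at $M'=R^3$ and using \eqref{tail}, we find
\begin{equation}\label{sumE}
\sum_{2\le M\le R}E_M\le\lambda^2A(R^3)+\lambda R^2\frac V{R^3}\le\lambda^2\big(1+A(R^3)\big).
\end{equation}
Since $\M_y(F)$ is either zero or at least $1$, \eqref{average} gives
\[\sqrt{a_M}\le\E_y\M_y(F)^{1/2}\le\E_y\M_y(F)\le E_M.\]
This proves \eqref{l1}.

Now let $R\le B^{1/12}$, and write $F=F^\flat+F^\sharp$ with $F^\flat=\sum_{M'\le R^4}F_{M'}$. If $M'=Mg$ divides $N$, then $F_{M'}(r,y)$ depends on $y$ only through digits that take $g$ equally likely values. Hence $\E_r|F_{M'}(r,y)|^2\le g\|F_{M'}\|_2^2$, and $\M_y(F_{M'})\le\lambda a_{M'}$. It follows that $\M_y(F^\flat)\le\lambda S(R^4)^2$ for every $y$. Also
\[\E_y\M_y(F^\sharp)\le\lambda MV/R^4\le\lambda/R^2.\]
So, outside a set of $y$ of probability at most $\lambda/R^2$, we have $\M_y(F)\le\lambda(1+S(R^4))^2$. For these $y$ we represent $\alpha_y$ by Lemma~\ref{loxton}. For the exceptional $y$ we use its definition, in which the coefficients have total modulus at most $R$. By \eqref{average},
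\[b_M\le\lambda^C\big(1+S(R^4)\big)^2E_M+\lambda/R.\]
Summing over $M$ and using \eqref{sumE} and \eqref{l1}, we obtain \eqref{wiener}.
\end{proof}

Next we use the fact that $F$ never vanishes.

\begin{prop}\label{large}
If $V^6\le R\le B$, then $A(R)\ge(\log R)^{1/5}$.
\end{prop}
\begin{proof}
Put $R_1=R^{1/3}\ge V^2$, $S=S(R_1)$ and $\rho=\min|\sigma_i|$. Let $d_0\le d\le R_1^{1/4}$ and write $q_M=M/(M,d)$. Consider the decomposition $F(d\,\cdot)=\sum_MF_M(d\,\cdot)$.

The terms with $q_M=1$ add up to the mean of $F(d\,\cdot)$. This is $o(1)$, by \eqref{window} with $\ell=\lfloor B\rfloor$ and the bound $\Delta(d)\le d$. The terms with $M>R_1$ add up to a function of norm at most $(dV/R_1)^{1/2}=o(1)$. Since $\|F(d\,\cdot)\|_2\ge\rho$, we deduce from \eqref{dilate} that
\[\sum_{\substack{M\le R_1\\ q_M>1}}\sqrt{a_M/q_M}\ge\rho/2.\]
The terms with $q_M>D:=(4S/\rho)^2$ contribute at most $\rho/4$. So there is an integer $1<q\le D$ with
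\[\sum_{\substack{M\le R_1\\ q_M=q}}\sqrt{a_M}\ge\frac\rho{4D}.\]
All these $M$ divide $dq$, and none divides $d$.

Start with $d=d_0$, and repeatedly replace $d$ by $dq$ until $d>R_1^{1/4}$. Different steps use disjoint sets of $M$, so there are at most $4DS/\rho\ll S^3$ steps. Each multiplies $d$ by at most $D$. Therefore $\log R\ll S^3\log(2+S)$, and $S\ge(\log R)^{1/4}$. The result now follows from \eqref{l1}, applied to $R_1$.
\end{proof}

\section{An equidistribution lemma required for the application}
We need integers whose inverses are equidistributed to far larger moduli. Following Karatsuba's approach to short Kloosterman sums~\cite{Kar}, we take products of many variables. We estimate the resulting sums by the Hoeffding decomposition from the theory of $U$-statistics. A bar denotes the inverse to the relevant modulus, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer.

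\begin{lemma}\label{inverse}
For every large $m$ there is a random integer $d$, with $m\le d\le\exp(C(\log m)^3)$, such that the following holds. For all positive integers $M\le e^m$ and all $r\in\Z$, we have $\mathbb P((d,M)>1)\le m^{-5}$ and
\[\Big|\E\,1_{(d,M)=1}e\Big(\frac{r\overline d}M\Big)-\frac1{\varphi(M)}\sideset{}{^*}\sum_{v\bmod M}e\Big(\frac{rv}M\Big)\Big|\le m^{-5}.\]
\end{lemma}
\begin{proof}
Let $z=m^{200}$ and $T=z^u$, where $u$ is a large absolute constant. Let $\mathcal R$ be the set of integers in $(T,2T]$ with no prime factor below $z$. By the fundamental lemma of the sieve~\cite[Chapter 6]{IK}, we have $|\mathcal R|\gg T/\log z$. For $q<z$, the same lemma shows that each reduced class modulo $q$ contains between $\frac12|\mathcal R|/\varphi(q)$ and $\frac32|\mathcal R|/\varphi(q)$ elements of $\mathcal R$.

A nonzero integer $j$ with $|j|\le e^m$ has at most $m$ prime factors $p\ge z$. So for uniform $n\in\mathcal R$,
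\begin{equation}\label{coprime}
\mathbb P\big((n,j)>1\big)\le m^{-198}.
\end{equation}

Put $k=\lceil10\log m/\log2\rceil$, $g=2\lceil\log T\rceil$ and $s=C_1g$, where $C_1$ is a large absolute integer. Let $d$ be the product of $k(s-1)$ independent uniform elements of $\mathcal R$. It has the required size, and $\mathbb P((d,M)>1)\le m^{-197}$ by \eqref{coprime}.

Let $q$ be the denominator of $\xi=r/M$ in lowest terms. Suppose that $q\le m^{100}$. Every nonprincipal character modulo $q$ has mean at most $1/2$ in modulus on $\mathcal R$. Hence $d$ lies in each reduced class modulo $q$ with probability $1/\varphi(q)+O(m^{-200})$, and the lemma follows.

Now suppose that $q>m^{100}$. The normalized Ramanujan sum in the statement is at most $1/\varphi(q)\le m^{-99}$ in modulus. At a cost of $O(m^{-197})$, we may draw the factors of $d$ from the uniform measure $\mu$ on the elements of $\mathcal R$ coprime to $M$. It then suffices to prove that $\E e(\xi\overline d)\ll m^{-9}$.

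We first show that, for every fraction $\xi'$ with denominator exactly $q$,
\begin{equation}\label{bilinear}
\E_{n\sim\mu}\big|\E_{x,x'\sim\mu}e(\xi'\overline nxx')\big|\ll m^{-49}.
\end{equation}
Put $\theta=\xi'\overline n$. Suppose that $\|w\theta\|\le T^{-3/2}$ for some $1\le w\le m^{100}$. Write $w\theta\equiv j/q\pmod1$ with $|j|\le qT^{-3/2}$. Then $w\xi'\equiv nj/q$ and $|nj|<q/2$, so $n$ divides the integer $q\|w\xi'\|$. This integer does not depend on $n$, and it is nonzero because $w<q$. By \eqref{coprime}, such a $w$ exists with probability $O(m^{-98})$.

For the other $n$, Dirichlet's theorem gives a reduced fraction $a/w$ with $|\theta-a/w|\le w^{-2}$ and $m^{100}<w\le T^{3/2}$. Vinogradov's bilinear estimate~\cite[Chapter 13]{IK} then bounds the inner mean in \eqref{bilinear} by
\[\ll\Big(\frac1w+\frac1T+\frac w{T^2}\Big)^{1/2}(\log T)^3\ll m^{-49}.\]
This proves \eqref{bilinear}.

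Take a $k\times s$ array of independent samples $n_{i,t}$ from $\mu$, and let $D$ be their product. If we omit one entry from each row, the product of the others is distributed like $d$. Its inverse is $\overline D$ times the product of the omitted entries. Let $\mu_i$ be the empirical measure of row $i$. Averaging over the omitted entries, we get
\[\E e(\xi\overline d)=\E\int e(\xi\overline Dx_1\cdots x_k)\,d\mu_1(x_1)\cdots d\mu_k(x_k).\]
Write $\mu_i=\mu+\nu_i$ and expand the product measure.

In the terms with at least two factors $\mu$, expand each $\nu_i=\mu_i-\mu$ again. This gives at most $3^k\le3m^{16}$ products of probability measures, each having the factor $\mu$ in two positions, say $i$ and $i'$. In such a product, fix all the entries of the array except $n_{i,1}$, and all the variables of integration except $x_i,x_{i'}$. Then \eqref{bilinear} applies with $n=n_{i,1}$. These terms therefore contribute $O(m^{-33})$ in total.

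Each of the remaining $k+1$ terms is the value at $\theta=\xi\overline D$ of a random trigonometric polynomial $\Theta(\theta)$. This polynomial is the integral of $e(\theta x_1\cdots x_k)$ against a product with at least $k-1$ factors $\nu_i$. For any function $h$, the Marcinkiewicz--Zygmund inequality gives
\[\E\Big|\int h\,d\nu_i\Big|^g\le\big(C\sqrt{g/s}\big)^g\int|h|^gd\mu.\]
Applying it to one row at a time, conditionally on the others, we get $\E|\Theta(\theta)|^g\le(C\sqrt{g/s})^{g(k-1)}$ for each fixed $\theta$. The polynomial $\Theta^{g/2}$ has at most $g(2T)^k$ frequencies, so $\sup|\Theta|^g\le g(2T)^k\int_0^1|\Theta|^g$. Hence
\[\E\sup_\theta|\Theta(\theta)|\le2e^k\big(C\sqrt{g/s}\big)^{k-1}\ll2^{-k}\le m^{-10},\]
provided $C_1$ is large enough. These terms contribute $O(km^{-10})$, and the lemma is proved.
\end{proof}

\section{Application to the Erd\H{o}s discrepancy problem}
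We can now prove our main results. Theorem~\ref{sets} is the case $f=1_{\mathcal S}-\tau$ of the following statement.

\begin{restated}
Let $f$ take values in $\{1,-1\}$, or in $\{1-\tau,-\tau\}$ with $0<\tau<1$. If $0<\gamma<1/3$, then $\Delta(d)>\exp((\log d)^\gamma)$ for infinitely many $d$.
\end{restated}
\begin{proof}
If not, then \eqref{hyp} holds, and we have $B,V,F$ as above with $B$ arbitrarily large.

We first choose a scale at which $A(R)$ grows slowly. Fix $\eta>0$ with $3\beta<1-\eta$, and put $\kappa=100^{2/\eta}$. Consider
\[L_i=B^{100^{-i}},\qquad0\le i\le i_0=\Big\lfloor\frac{\eta\log\log B}{\log100}\Big\rfloor.\]
We have $\log L_i\ge(\log B)^{1-\eta}$, so Proposition~\ref{large} applies to each $L_i$. If $A(L_{i-1})>A(L_i)^\kappa$ for all $1\le i\le i_0$, then $\log A(B)\ge\kappa^{i_0}\gg(\log B)^2$, contrary to \eqref{tail}. So for some $L=L_i$ with $i\ge1$, writing $A=A(L)$, we have
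\[L^{100}\le B,\qquad A(L^{100})\le A^\kappa,\qquad(\log L)^{1/5}\le A\le V.\]

Put $m=A^{3\kappa+6}$. Then $L^8\le e^m$, and \eqref{wiener} with $R=L^8$ gives
\begin{equation}\label{total}
\sum_{2\le M\le L^8}b_M\le m.
\end{equation}
Let $d$ be the random integer of Lemma~\ref{inverse}. Then
\begin{equation}\label{size}
\log d\ll(\log A)^3\le(\log B)^{3\beta}=o(\log L),
\end{equation}
so that $d_0\le d\le L$.

Let $G(x)=F(dx)$. By \eqref{window} and Parseval's identity, for each $\ell\le L$,
\[\sum_{2\le M\le L}|\widehat G(1/M)|^2\frac{\sin^2(\pi\ell/M)}{\sin^2(\pi/M)}\le(2\Delta(d)+1)^2.\]
The mean of the fraction over $\ell\le L$ is $\gg M^2$. Put $G^\flat(x)=\sum_{M'\le L^8}F_{M'}(dx)$. By \eqref{dilate} and \eqref{tail}, $\|G-G^\flat\|_2^2\le dV/L^8\le L^{-6}$. Therefore
\begin{equation}\label{upper}
\sum_{2\le M\le L}\big|M\widehat{G^\flat}(1/M)\big|^2\ll\Delta(d)^2+1.
\end{equation}

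The coefficient $\widehat{G^\flat}(1/M)$ is the sum of $\widehat F(\theta)$ over the $\theta$ with denominator $M'\le L^8$ and $d\theta\equiv1/M\pmod1$. For such $\theta$ we have $M=M'/(M',d)$, so each $M'$ occurs for at most one $M$.

The case $(M',d)=1$ arises exactly when $(M,d)=1$, and then $\theta=\overline d/M$. If $(M',d)>1$, at most $(M',d)=M'/M$ values of $\theta$ with denominator $M'$ occur, and each has $|\widehat F(\theta)|\le b_{M'}/M'$. Hence
\[\sum_{2\le M\le L}\big|M\widehat{G^\flat}(1/M)-1_{(d,M)=1}\psi_M(\overline d)\big|\le\mathcal E:=\sum_{\substack{M'\le L^8\\ (M',d)>1}}b_{M'}.\]
By \eqref{total} and Lemma~\ref{inverse}, we have $\mathcal E\le m$ and $\E\,\mathcal E\le m^{-4}$, so $\E\,\mathcal E^2\le1$. Taking expectations in \eqref{upper} now gives
\[\sum_{2\le M\le L}\E\,1_{(d,M)=1}|\psi_M(\overline d)|^2\ll\E\,\Delta(d)^2+1.\]

On the other hand, expand $|\psi_M|^2$ using an optimal representation \eqref{rep}, and apply Lemma~\ref{inverse} to each term. This yields
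\[\E\,1_{(d,M)=1}|\psi_M(\overline d)|^2\ge\frac1{\varphi(M)}\sideset{}{^*}\sum_v|\psi_M(v)|^2-\frac{b_M^2}{m^5}\ge a_M-\frac{b_M^2}{m^5}.\]
Summing over $M$ and using \eqref{total}, \eqref{hyp} and \eqref{size}, we arrive at
\[A\ll\E\,\Delta(d)^2+1\le\exp\big(O\big((\log A)^{3\gamma}\big)\big).\]
This is impossible, because $3\gamma<1$ and $A\ge(\log L)^{1/5}$ tends to infinity with $B$.
\end{proof}

\end{document}
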